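\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsfonts}

\def\Ga{{\it \Gamma}}
\def\Cay{{\sf Cay}} \def\Aut{{\sf Aut}} \def\End{{\sf End}} \def\tr{{\sf tr}}
\def\A{{\sf A}} \def\Sy{{\sf S}}
\def\SL{{\sf SL}} \def\GL{{\sf GL}} \def\PSL{{\sf PSL}} \def\PSp{{\sf PSp}}
\def\I{{\sf I}}
\def\bG{{\bf G}} \def\KK{{\mathbb K}} \def\LL{{\mathbb L}}
\def\cE{{\mathcal E}} \def\cC{{\mathcal C}}
\def\eps{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\begin{document}

\title[Arc-transitive Cayley expanders on simple groups]
{Arc-transitive Cayley expanders on nonabelian simple groups with prime valency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{05C25, 05C48, 20B25, 20D06}

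\begin{abstract}
In 1989, Babai, Kantor and Lubotzky conjectured that the finite nonabelian simple groups have Cayley graphs of bounded valency forming an expander family. The conjecture has since been confirmed with large generating sets, while two generators were known to suffice for groups of bounded rank and for some special families. In this paper we prove it with the least possible valency: there is an absolute constant $\eps>0$ such that every finite nonabelian simple group has a cubic Cayley graph which is an $\eps$-expander. More precisely, for each odd prime $p$, all simple groups generated by an involution and an element of order $p$ have uniformly expanding generators of these orders. This gives them arc-transitive Cayley expanders of valency $p$. We also prove that, in bounded rank and bounded valency, connected Cayley graphs of logarithmic girth on simple groups are expanders.
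\end{abstract}

\maketitle

\noindent{\footnotesize{\sc Keywords.} Cayley graph, simple group, arc-transitive graph, expander.}

\section{Introduction}

All graphs in this paper are finite, simple and undirected. Groups are finite, apart from the algebraic and linear groups needed for Lemma~\ref{lm-generic}. Groups act on the right, and logarithms are natural.

Let $G$ be a group and let $S=S^{-1}\subseteq G\setminus\{1\}$. The {\it Cayley graph} $\Ga=\Cay(G,S)$ has vertex set $G$, with $g$ joined to $sg$ for all $s\in S$. It is {\it normal} if the right translations form a normal subgroup of $\Aut(\Ga)$, and {\it arc-transitive} if $\Aut(\Ga)$ is transitive on ordered pairs of adjacent vertices. A graph is an {\it $\eps$-expander} if every set $A$ containing at most half of the vertices has at least $\eps|A|$ neighbours outside $A$. An {\it expander family} is a family of $\eps$-expanders with a common $\eps>0$. For an odd prime $p$, a group is {\it $(2,p)$-generated} if it is generated by an involution and an element of order $p$.

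The automorphism groups of arc-transitive Cayley graphs of prime valency $p$ on nonabelian simple groups have been studied intensively. We refer to \cite{XFWX}, \cite{DFZ} and \cite{PYL} for $p=3$, $5$ and $7$, to Yin, Feng, Zhou and Chen \cite{YFZC} for $p\geq 11$ with solvable vertex stabilizer, and to \cite{LiLu,DLY} for later developments. These works show that non-normal graphs are exceptional. Indeed, by Fang, Ma and Wang \cite{FMW}, there are only finitely many connected ones for each $p$. A connected normal arc-transitive Cayley graph of odd prime valency $p$ has the form
\begin{equation}\label{eq-normal}
\Cay(G,\{t,t^\alpha,\dots,t^{\alpha^{p-1}}\}),
\end{equation}
where $t$ is an involution and $\alpha\in\Aut(G)$ has order $p$. So almost all the graphs in question are built from a single involution and a single automorphism. It is natural to ask how well connected such graphs can be.

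Without any symmetry requirement, this question has a long history. Babai, Kantor and Lubotzky \cite{BKL} conjectured that the nonabelian simple groups have Cayley graphs of bounded valency which form an expander family. This was proved by Kassabov, Lubotzky and Nikolov \cite{KLN,Kas1,Kas2,Lub2,Nik} for all groups but the Suzuki groups, and by Breuillard, Green and Tao \cite{BGT2} for these. The bound given in \cite{KLN} for the number of generators is $1000$. Every simple group is generated by two elements, and this suggests the following problem.

\begin{problem}\label{prob1}
Can the nonabelian simple groups be made into an expander family using two generators, or even using cubic Cayley graphs?
\end{problem}

For the groups $\PSL(2,q)$ with $q$ prime, the answer is positive by Selberg's theorem (see \cite{Lub1}). Extending the work of Bourgain and Gamburd \cite{BG}, Breuillard, Green, Guralnick and Tao \cite{BGGT} proved that two random elements of a simple group of Lie type give an expander, with a constant depending on the rank. Caprace and Kassabov \cite{CK} constructed tetravalent Cayley expanders on the alternating groups of degree $q^7-1$ with $q$ an odd prime. For the weaker property of logarithmic diameter, cubic examples on linear groups of large rank are due to Kantor \cite{Kantor}. As far as we know, Problem~\ref{prob1} has remained open, even for the alternating groups. In view of \eqref{eq-normal}, we also consider its symmetric version.

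\begin{problem}\label{prob2}
Given an odd prime $p$, can the nonabelian simple groups of order divisible by $p$ be made into an expander family using arc-transitive Cayley graphs of valency $p$?
\end{problem}

Our main theorem says that generation is the only obstruction.

\begin{theorem}\label{th1}
For each odd prime $p$ there is $\eps(p)>0$ with the following property. Every $(2,p)$-generated nonabelian simple group $G$ contains an element $x$ of order $p$ and an involution $t$ such that
\begin{itemize}
\item[\rm (1)] the cubic graph $\Cay(G,\{x,x^{-1},t\})$ is an $\eps(p)$-expander, and
\item[\rm (2)] $\Cay(G,\{t,t^x,\dots,t^{x^{p-1}}\})$ is an arc-transitive $\eps(p)$-expander of valency $p$.
\end{itemize}
This applies to all but finitely many nonabelian simple groups of order divisible by $p$, other than $\PSp(4,2^f)$ and $\PSp(4,3^f)$ when $p=3$.
\end{theorem}

The last sentence is a known generation result (Proposition~\ref{pr-gen}). For $p=3$, the theorem says that all finite nonabelian simple quotients of the modular group can be realized with a uniform spectral gap. The cases $p=3$ and $p=5$ together solve Problem~\ref{prob1}.

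\begin{corollary}\label{cor}
There is an absolute constant $\eps>0$ such that every nonabelian simple group $G$ is generated by an element $x$ and an involution $t$ for which the cubic graph $\Cay(G,\{x,x^{-1},t\})$ is an $\eps$-expander.
\end{corollary}

In bounded rank, we use the method of Bourgain and Gamburd, which requires a random walk to escape quickly from every proper subgroup. In \cite{BGGT} this is verified for uniformly random pairs by means of strongly dense free subgroups. We show that, for an arbitrary generating set, it is enough to escape from the trivial subgroup.

\begin{theorem}\label{th2}
Let $r$ and $d$ be positive integers and let $0<\gamma\leq 1$. Then there is $\eps>0$ with the following property. Let $G$ be a simple group of Lie type of rank at most $r$, and let $\Ga$ be a connected Cayley graph of $G$ with valency at most $d$. Suppose that, for some $n\leq\gamma^{-1}\log|G|$, the simple random walk on $\Ga$ is at its starting vertex after $2n$ steps with probability at most $|G|^{-\gamma}$. Then $\Ga$ is an $\eps$-expander.

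In particular, the connected Cayley graphs of these groups with valency at most $d$ and girth at least $\gamma\log|G|$ form an expander family.
\end{theorem}

The statement on girth was proved in \cite{BG} for $\SL(2,q)$ with $q$ prime. A related recent result of Becker and Breuillard \cite{BB} gives expansion for all generating sets in bounded rank over prime fields, outside a small exceptional set of primes. Theorem~\ref{th2} has a hypothesis on the generating set, but it covers every field.

We do not estimate $\eps(p)$, and we treat only inner automorphisms $\alpha$ in \eqref{eq-normal}. The following question is left open.

\begin{problem}
Can $\eps(p)$ in Theorem~\ref{th1} be chosen independently of $p$?
\end{problem}

Section~\ref{prelim} collects the results that we quote. Theorem~\ref{th2} is proved in Section~\ref{proofth2}, and Theorem~\ref{th1} and Corollary~\ref{cor} are proved in Section~\ref{proofth1}.

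\section{Preliminary}\label{prelim}

For a subset $T$ of a group $G$, the {\it Kazhdan constant} $\kappa(G,T)$ is the infimum of $\max_{s\in T}\|vs-v\|$ over all unit vectors $v$ in all unitary representations of $G$ without nonzero fixed vectors. It is positive exactly when $T$ generates $G$, and it does not decrease on passing to a quotient of $G$. The graph $\Cay(G,S)$ is a $\frac14\kappa(G,S)^2$-expander. Conversely, if it is an $\eps$-expander, then $\kappa(G,S)$ has a positive lower bound in terms of $\eps$ and $|S|$ (see \cite[Chapter 4]{Lub1}).

The following properties are standard, and we include the short proofs.

\begin{proposition}\label{pr-kaz}
Let $G$ be a group and $T\subseteq G$.
\begin{itemize}
\item[\rm (1)] If every element of a set $T'$ is a word of length at most $m$ in $T\cup T^{-1}$, then $\kappa(G,T)\geq\kappa(G,T')/m$.
\item[\rm (2)] If $G=H_1H_2\cdots H_m$ for subgroups $H_i$ with $\kappa(H_i,T\cap H_i)\geq c>0$, then $\kappa(G,T)\geq c/(2m)$.
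\item[\rm (3)] If $\max_{s\in T}\|vs-v\|\geq c$ for all unit vectors $v$ in all nontrivial irreducible unitary representations, then $\kappa(G,T)\geq c/\sqrt{|T|}$.
\item[\rm (4)] Let $G$ be perfect, let $Z$ be a central subgroup, and let $\overline T$ be the image of $T$ in $G/Z$. For each unit vector $v$ in a nontrivial irreducible unitary representation of $G$, there is $s\in T$ such that $\|vs-\lambda v\|\geq\frac12\kappa(G/Z,\overline T)$ for all scalars $\lambda$ with $|\lambda|=1$.
\end{itemize}
\end{proposition}

\begin{proof}
Part (1) is the triangle inequality. In (2), let $v$ be a unit vector in a representation without nonzero fixed vectors, and put $\delta=\max_{s\in T}\|vs-v\|$. Then $v$ is within $\delta/c$ of a vector fixed by $H_i$, so each element of $H_i$ moves $v$ by at most $2\delta/c$. Thus $\|vg-v\|\leq 2m\delta/c$ for all $g\in G$, and averaging over $g$ gives $1\leq 2m\delta/c$. Part (3) holds because the inequality $\sum_{s\in T}\|vs-v\|^2\geq c^2\|v\|^2$ passes to orthogonal sums.

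In (4), the representation has dimension $m\geq2$. By Schur's lemma, $G/Z$ acts by conjugation on the operators of trace zero, with no nonzero fixed vector. Let $E_v$ be the orthogonal projection onto the line spanned by $v$. In the Hilbert--Schmidt norm, $\|E_v-\frac1m\|\geq 1/\sqrt2$ and $\|E_{vs}-E_v\|\leq\sqrt2\,\|vs-\lambda v\|$. The assertion follows.
\end{proof}

The next proposition is the theorem of Kassabov, Lubotzky and Nikolov \cite{KLN}, whose proof is given in \cite{Kas1,Kas2,Lub2,Nik}.

\begin{proposition}\label{pr-KLN}
There are absolute constants $k_0$ and $\kappa_0>0$ such that every alternating or classical simple group $G$ has a subset $T$ with $|T|\leq k_0$ and $\kappa(G,T)\geq\kappa_0$.
\end{proposition}

We also need the covering theorem of Liebeck and Shalev \cite[Theorem 1.1]{LS2}.

\begin{proposition}\label{pr-cover}
There is an absolute constant $c$ such that, if $C\neq\{1\}$ is a conjugacy class of a nonabelian simple group $G$, then $C^m=G$ for all $m\geq c\log|G|/\log|C|$.
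\end{proposition}

When $2p$ divides $|G|$, let $P_{2,p}(G)$ be the probability that a random involution and a random element of order $p$ generate $G$. The following result was completed by Burness, Gerhardt and Guralnick \cite{BGG}, and its second part is from \cite{LS1}.

\begin{proposition}\label{pr-gen}
Fix an odd prime $p$. Then $P_{2,p}(G)\to1$ as $|G|\to\infty$ through the nonabelian simple groups of order divisible by $p$, provided that the groups $\PSp(4,q)$ are omitted when $p=3$. The group $\PSp(4,q)$ is not $(2,3)$-generated if $q$ is a power of $2$ or $3$, and $P_{2,3}(\PSp(4,q))\to\frac12$ as $q\to\infty$ through the other prime powers.
\end{proposition}

An {\it irredundant base} of a permutation group $G$ is a sequence $y_1,\dots,y_j$ of points such that $G>G_{y_1}>G_{y_1y_2}>\cdots>G_{y_1\cdots y_j}=1$, with all inclusions strict. Gill and Liebeck \cite[Theorem 1]{GL} proved the following.

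\begin{proposition}\label{pr-base}
For each $r$ there is an integer $b=b(r)$ such that, in every nontrivial primitive action of a simple group of Lie type of rank at most $r$, all irredundant bases have length at most $b$.
\end{proposition}

We write $\mu_S$ for the uniform probability measure on $S$, and $\mu^n$ for the $n$-fold convolution of a measure $\mu$. The next proposition is the Bourgain--Gamburd criterion \cite{BG} (see \cite{BGGT} or \cite[Section 1.4]{Tao}). The other two hypotheses of that criterion, quasirandomness and the product theorem, hold for these groups by \cite{LaS} and \cite{BGT1,PS}.

\begin{proposition}\label{pr-BG}
For all $r$, $d$ and $\beta>0$ there is $\eps>0$ with the following property. Let $G$ be a simple group of Lie type of rank at most $r$, and let $\Cay(G,S)$ be connected with $|S|\leq d$. Suppose that there is $j\leq\beta^{-1}\log|G|$ such that $\mu_S^{2j}(H)\leq|G|^{-\beta}$ for all proper subgroups $H$ of $G$. Then $\Cay(G,S)$ is an $\eps$-expander.
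\end{proposition}

A simple group $G$ of Lie type lies in a simple algebraic group $\bG$ of adjoint type over the algebraic closure $\KK$ of a finite field, as the derived group of the fixed points of a Steinberg endomorphism. The Schwartz--Zippel estimates of \cite[Section 5]{BGGT}, which include the twisted groups, give the following.

\begin{proposition}\label{pr-SZ}
For each $r$ there are $m,c_1,c_2>0$ with the following property. If $G$ has rank at most $r$, then $\bG$ has an embedding in $\SL(m,\KK)$ such that every polynomial of degree at most $D$ in the matrix entries either vanishes on $\bG$, or vanishes on at most $c_1D|G|^{1-c_2}$ elements of $G$.
\end{proposition}

Finally, we quote Breuillard's uniform version of the Tits alternative \cite[Theorem 1.1]{Bre}.

\begin{proposition}\label{pr-Tits}
For each $m$ there is an integer $c_3$ with the following property. Let $\LL$ be any field, and let $S=S^{-1}$ be a finite subset of $\GL(m,\LL)$ such that $\langle S\rangle$ has no solvable subgroup of finite index. Then two words of length at most $c_3$ in $S$ freely generate a free group of rank $2$.
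\end{proposition}

\section{Proof of Theorem \ref{th2}}\label{proofth2}

The following notation is fixed for the whole section.

\medskip
\noindent{\bf Assumption:} $G$ is a simple group of Lie type of rank at most $r$, $\Cay(G,S)$ is connected with $|S|\leq d$, and $\nu=\mu_S^2$ satisfies $\nu^n(1)\leq|G|^{-\gamma}$ for some $n\leq\gamma^{-1}\log|G|$, where $0<\gamma\leq1$.
\medskip

The support of $\nu$ is $\Sigma=S^2$. It contains $1$, and it generates $G$ because $G$ has no subgroup of index $2$. Also $|\Sigma|\leq d^2$, and $\nu(s)\geq d^{-2}$ for $s\in\Sigma$.

For a $G$-set $Y$, define an operator $P$ on real functions on $Y$ by $Pf(y)=\sum_s\nu(s)f(ys)$. It is the square of a self-adjoint contraction, so its eigenvalues lie in $[0,1]$. For a nonempty subset $A$ of $Y$, put
$$\phi(A)=\sum_s\nu(s)\frac{|As\setminus A|}{|A|}=1-\frac{\langle P1_A,1_A\rangle}{|A|}.$$

We first observe that small sets expand in the regular action.

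\begin{lemma}\label{lm-regular}
If $F$ is a nonempty subset of a regular $G$-orbit and $\phi(F)\leq\gamma^2/4$, then $|F|\geq|G|^{\gamma/2}$.
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, $\nu^n(g)\leq\nu^n(1)$ for all $g\in G$. Applying Jensen's inequality to the spectral decomposition of $P$, we get
$$|F|^2|G|^{-\gamma}\geq\langle P^n1_F,1_F\rangle\geq(1-\phi(F))^n|F|\geq e^{-n\gamma^2/2}|F|\geq|G|^{-\gamma/2}|F|.$$
The lemma follows.
\end{proof}

The key step transfers this to primitive actions. The idea is that a bounded Cartesian power of an almost invariant set lies largely in regular orbits.

\begin{lemma}\label{lm-primitive}
There are $\eta,\delta\in(0,1)$, depending only on $r$, $d$ and $\gamma$, with the following property. If $M$ is a maximal subgroup of $G$ and $Y$ is the set of its right cosets, then $\phi(A)>\eta$ for every nonempty $A\subseteq Y$ with $|A|<|G|^\delta$.
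\end{lemma}

\begin{proof}
Take $b=b(r)$ from Proposition~\ref{pr-base}, and set
$$D=d^{2b},\qquad m=4bD,\qquad \eta=\min\Big\{\frac1{2bd^2D},\frac{\gamma^2}{8m}\Big\},\qquad \delta=\frac{\gamma}{2m}.$$
Let $A\subseteq Y$ be nonempty with $\phi(A)\leq\eta$. We must show that $|A|\geq|G|^\delta$.

\medskip
\noindent{\bf Claim:} Every $g\neq1$ in $G$ moves at least $|A|/(2D)$ points of $A$.
\medskip

Fix $y\in Y$, and let $G_j$ be the pointwise stabilizer of $y\Sigma^j$. Then $G_{j+1}=\bigcap_{s\in\Sigma}G_j^s\leq G_j$. If $G_{j+1}=G_j$, then $G_j$ is a proper normal subgroup of $G$, and so it is trivial. Hence the chain $G>G_0\geq G_1\geq\cdots$ decreases strictly until it reaches $1$. Refining it one point at a time gives an irredundant base, and therefore $G_b=1$.

Thus for each $y\in A$ there is $w\in\Sigma^b$ such that $g$ moves $yw$. Since $|\Sigma^b|\leq D$, a single $w$ serves for at least $|A|/D$ points $y$, and $g$ moves at least $|A|/D$ points of $Aw$. Now $|As\setminus A|\leq d^2\eta|A|$ for all $s\in\Sigma$, so $|Aw\setminus A|\leq bd^2\eta|A|\leq|A|/(2D)$. This proves the Claim.

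\medskip
Choose $y_1,y_2,\dots$ independently and uniformly from $A$. As long as the pointwise stabilizer of the chosen points is nontrivial, the next point makes it smaller with probability at least $1/(2D)$, by the Claim. This can happen at most $b$ times. So the expected number of points needed to reach the trivial group is at most $2bD=m/2$. Let $A^*$ be the set of tuples in $A^m$ with trivial stabilizer. Markov's inequality gives $|A^*|\geq|A|^m/2$.

The set $A^*$ is the intersection of $A^m$ with the union of the regular $G$-orbits on $Y^m$. Hence
$$|A^*s\setminus A^*|\leq|A^ms\setminus A^m|\leq m|As\setminus A||A|^{m-1}\quad\mbox{for all }s\in\Sigma,$$
and $\phi(A^*)\leq2m\eta\leq\gamma^2/4$. But $\phi(A^*)$ is a weighted average of the numbers $\phi(F)$, where $F$ runs over the nonempty intersections of $A^*$ with regular orbits. So some such $F$ has $\phi(F)\leq\gamma^2/4$. By Lemma~\ref{lm-regular}, $|A|^m\geq|F|\geq|G|^{\gamma/2}$, as required.
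\end{proof}

To pass from expansion of small sets to return probabilities we use a standard truncation argument (compare \cite{GMT}).

\medskip
\noindent{\bf Proof of Theorem~\ref{th2}:} A finite set of connected graphs is an expander family, so we may assume that $|G|$ is large in terms of $r$, $d$ and $\gamma$. Let $M$, $Y$, $\eta$ and $\delta$ be as in Lemma~\ref{lm-primitive}. Put $u=|G|^\delta$ and
$$\cE(f)=\langle f-Pf,f\rangle=\frac12\sum_{y,s}\nu(s)\big(f(y)-f(ys)\big)^2.$$
Let $h\geq0$ be supported on fewer than $u$ points. Applying Lemma~\ref{lm-primitive} to the sets $\{y\mid h(y)^2>\lambda\}$, integrating over $\lambda>0$ and using the Cauchy--Schwarz inequality, we obtain
$$\eta\|h\|^2\leq\frac12\sum_{y,s}\nu(s)\big|h(y)^2-h(ys)^2\big|\leq\sqrt{2\cE(h)}\,\|h\|.$$
Thus $\cE(h)\geq\frac12\eta^2\|h\|^2$.

Now let $f$ be a probability distribution on $Y$, and take $h=\max\{f-1/u,0\}$. Then $h$ is supported on fewer than $u$ points, $\cE(f)\geq\cE(h)$, and $\|h\|^2\geq\|f\|^2-2/u$. Since $\|Pf\|^2\leq\langle Pf,f\rangle=\|f\|^2-\cE(f)$, it follows that
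$$\|Pf\|^2-\frac2u\leq\Big(1-\frac{\eta^2}2\Big)\Big(\|f\|^2-\frac2u\Big).$$
Start from the distribution $f$ concentrated on the coset $M$, and iterate $j=\lceil2\eta^{-2}\log u\rceil$ times. This gives $\|P^jf\|^2\leq3/u$, and hence
$$\mu_S^{2j}(M)\leq\sqrt3\,|G|^{-\delta/2}.$$
The integer $j$ does not depend on $M$, and every proper subgroup lies in some $M$. Therefore Proposition~\ref{pr-BG} applies, and the first assertion follows.

Finally, let $\Ga$ be any connected Cayley graph of $G$ with valency $d_0\leq d$ and girth at least $\gamma\log|G|$. Since $G$ is nonsolvable, $d_0\geq3$. For $n=\lfloor\frac13\gamma\log|G|\rfloor$, the return probability after $2n$ steps is the same as on the $d_0$-regular tree. By \cite{Kesten}, it is at most $(4(d_0-1)/d_0^2)^n\leq(8/9)^n$. This is less than $|G|^{-\gamma/30}$ for large $G$, so the first assertion applies with $\gamma/30$ in place of $\gamma$. \qed

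\section{Proof of Theorem \ref{th1}}\label{proofth1}

We begin with groups of bounded rank.

\begin{lemma}\label{lm-generic}
For each $r$ there are $\eps,\gamma>0$ with the following property. Let $G$ be a simple group of Lie type of rank at most $r$ whose order is large in terms of $r$. Suppose that $G=\langle x,t\rangle$, where $t$ is an involution. Then, for all but at most $|G|^{1-\gamma}$ elements $g\in G$, the graph $\Cay(G,\{x,x^{-1},t^g\})$ is either disconnected or an $\eps$-expander.
\end{lemma}

\begin{proof}
Let $G\leq\bG\leq\SL(m,\KK)$ be as in Proposition~\ref{pr-SZ}. Let $\LL$ be the function field of $\bG$, and let $\xi\in\bG(\LL)$ be the generic point, that is, the matrix of coordinate functions. Put $S=\{x,x^{-1},t^\xi\}$ and $\Delta=\langle S\rangle\leq\SL(m,\LL)$. The entries of the elements of $\Delta$ are regular functions on $\bG$, and evaluation at $g\in\bG$ maps $\Delta$ onto $\langle x,t^g\rangle$.

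\medskip
\noindent{\bf Claim:} $\Delta$ has no solvable subgroup of finite index.
\medskip

Let $\rho:\bG\to\SL(U)$ be a nontrivial composition factor of the adjoint representation, and let $e=\dim U$. Then $2\leq e\leq\dim\bG$, and $U$ is irreducible for $G$ by Steinberg's restriction theorem (see \cite[Section 5.4]{KL}). Hence $\rho(G)$ spans $\End(U)$.

We may assume that $|G|>e!$. Then every subgroup $\Delta_0$ of index at most $e$ in $\Delta$ is mapped onto $G$ by evaluation at $1$. So $\rho(\Delta_0)$ contains $e^2$ matrices whose values at $1$ are linearly independent. These matrices are linearly independent over $\LL$, and so $\rho(\Delta_0)$ is absolutely irreducible. It follows that $\rho(\Delta)$ is an irreducible and primitive linear group over the algebraic closure of $\LL$.

Suppose that the Claim fails. By the Lie--Kolchin theorem, $\rho(\Delta)$ has a triangularizable normal subgroup of finite index. By Clifford's theorem and primitivity, this subgroup consists of scalars. These have determinant $1$, so $\rho(\Delta)$ is finite. Therefore the trace of each element of $\rho(\Delta)$ is a sum of roots of unity, and is a constant function on $\bG$.

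Choose $w_1,\dots,w_{e^2}\in\rho(\Delta)$ whose values at $1$ form a basis of $\End(U)$. The Gram determinant $\det(\tr(w_iw_j))$ is constant and nonzero. So the values of the $w_i$ at any $g\in\bG$ form a basis of $\End(U)$, and $\langle x,t^g\rangle$ is irreducible on $U$ for all $g\in\bG$. However, every element of $\bG$ lies in a Borel subgroup, and the Borel subgroups are conjugate. Thus $\langle x,t^g\rangle$ lies in a Borel subgroup for some $g$, and then it fixes a line of $U$. This contradiction proves the Claim.

\medskip
By Proposition~\ref{pr-Tits}, two words of length at most $c_3$ in $S$ freely generate a free group. Their squares $a_1,a_2$ also do so, and each is a product of at most $c_3$ elements of $S^2$. By Kesten's theorem \cite{Kesten}, every unit vector $f\in\ell^2(\Delta)$ satisfies
$$\|fa_1-f\|^2+\|fa_2-f\|^2\geq4-2\sqrt3>\frac12.$$
Hence $\|fs-f\|\geq1/(2c_3)$ for some $s\in S^2$. Since $\mu_S^2(s)\geq1/9$, the positive operator defined by $\mu_S^2$ on $\ell^2(\Delta)$ has norm at most $\lambda=1-1/(72c_3^2)$. So a random word of length $2n$ in $S$ is trivial in $\Delta$ with probability at most $\lambda^n$.

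Suppose that a word $w$ of length $2n$ is nontrivial in $\Delta$. Then some entry of $w-1$ is a nonzero function on $\bG$. Since $\xi^{-1}$ is the adjugate of $\xi$, this function is a polynomial of degree at most $2mn$. By Proposition~\ref{pr-SZ}, the value of $w$ at a random $g\in G$ is trivial with probability at most $2c_1mn|G|^{-c_2}$.

Write $S_g=\{x,x^{-1},t^g\}$ and take $n=\lfloor\log|G|\rfloor$. For a suitable $\gamma=\gamma(r)\in(0,1)$ and large $G$, we conclude that
$$\frac1{|G|}\sum_{g\in G}\mu_{S_g}^{2n}(1)\leq\lambda^n+2c_1mn|G|^{-c_2}\leq|G|^{-2\gamma}.$$
Thus $\mu_{S_g}^{2n}(1)\leq|G|^{-\gamma}$ for all but at most $|G|^{1-\gamma}$ elements $g$, and Theorem~\ref{th2} completes the proof.
\end{proof}

We turn to alternating groups and classical groups of large dimension. Here we cut the underlying space into boundedly many blocks, store an expanding set of a smaller group inside one involution, and recover it by short words. Recovering generators through commutators goes back to B.~H.~Neumann and H.~Neumann \cite{NN}. Isolating a short cycle as a power of the product of two generators is familiar from the coset diagrams of Higman and Conder \cite{Conder}, which were carried over to linear groups in \cite{LTW}. Bounded products of subgroups are used as in \cite{KLN,Nik}.

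To treat all families together, by a {\it space} $V$ we mean one of the following:
\begin{itemize}
\item[(a)] a finite set, with $\dim V=|V|$;
\item[(b)] a finite vector space without a form;
\item[(c)] a finite vector space with a nondegenerate alternating or hermitian form, or with a quadratic form whose polar form is nondegenerate.
\end{itemize}
Let $\I(V)$ be the symmetric group, the general linear group or the isometry group of $V$, respectively, and let $\Omega(V)$ be its derived group. The notation $V=A\perp B$ means a disjoint union, a direct sum or an orthogonal direct sum, respectively. Given such a decomposition, we let $\I(A)$ act trivially on $B$. We write $W^j$ for the sum of $j$ copies of $W$. A space is {\it split} if it is of type (a) or (b), or is an orthogonal sum of hyperbolic planes. We use the following standard facts (see \cite[Chapter 2]{KL}).

\begin{itemize}
\item[(S1)] If $\dim V\geq8$, then $\Omega(V)$ is quasisimple. Every alternating or classical simple group of large degree or dimension is the central quotient of some $\Omega(V)$.
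\item[(S2)] Let $V=A\perp B$ with $\dim A\geq8$. Then $\I(V)=\Omega(V)\I(A)$ and $\Omega(V)\cap\I(A)=\Omega(A)$. Moreover, each element of order $2$ in $\I(V)/\Omega(V)$ is represented by an involution of $\I(A)$. (Take a transposition, a reflection, or a product of two commuting reflections.)
\item[(S3)] For every $N\geq1$ we have $V\cong W^N\perp R$, where $W$ is split and $\dim R\leq2N$.
\item[(S4)] In type (c), a split space of dimension $2m$ contains an isometric copy of every vector space of dimension at most $m$ with a possibly degenerate form of the same kind.
\end{itemize}

\begin{lemma}\label{lm-product}
Let $V=B\perp A_1\perp\cdots\perp A_j$ with $j\geq1$, where $B$ is split, $\dim B\geq8$ and $\dim B\geq2\dim A_i$ for all $i$. Then $\Omega(V)$ is a product of fewer than $2^j$ subgroups, each of the form $\Omega(B\perp A_i)$.
\end{lemma}

\begin{proof}
Put $A=A_j$ and $C=A_1\perp\cdots\perp A_{j-1}$. We first show that
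\begin{equation}\label{eq-three}
\I(V)=\I(B\perp C)\,\I(A\perp B)\,\I(B\perp C).
\end{equation}
Given $g\in\I(V)$, it suffices to find $h\in\I(B\perp C)$ and $h'\in\I(A\perp B)$ with $ghh'\in\I(B\perp C)$.

In type (c), let $Y$ be the projection of $Ag$ to $B\perp C$. By (S4) and Witt's lemma, there is $h\in\I(B\perp C)$ with $Yh\subseteq B$. Then $Agh\subseteq A\perp B$. Witt's lemma now gives $h'\in\I(A\perp B)$ such that $ghh'$ is the identity on $A$, and hence lies in $\I(B\perp C)$. In type (a), the same argument works with $Y=Ag\setminus A$.

In type (b), define $Y$ as in type (c), and put $Z=(B\oplus C)\cap(B\oplus C)g$. Then $\dim Z-\dim Y\geq\dim C$. So there is a decomposition $B\oplus C=B'\oplus C'$ with $Y\subseteq B'$, $C'\subseteq Z$ and $\dim C'=\dim C$. Choose $h$ with $B'h=B$ and $C'h=C$. Then $Agh\subseteq A\oplus B$ and $C\subseteq(B\oplus C)gh$. Hence $(B\oplus C)gh=B''\oplus C$, where $A\oplus B=Agh\oplus B''$. Choose $h'$ to agree with $(gh)^{-1}$ on $Agh$ and to map $B''$ to $B$. Then $ghh'$ is the identity on $A$ and preserves $B\oplus C$. This proves \eqref{eq-three}.

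By \eqref{eq-three} and induction on $j$, the group $\I(V)$ is a product of $2^j-1$ subgroups $\I(B\perp A_i)$. By (S2), $\I(B\perp A_i)=\Omega(B\perp A_i)\I(B)$. As $\I(B)$ normalizes every $\Omega(B\perp A_i)$, all factors from $\I(B)$ can be collected at the right end. For an element of $\Omega(V)$, the collected factor lies in $\Omega(V)\cap\I(B)=\Omega(B)$, and it is absorbed by the preceding factor.
\end{proof}

\begin{lemma}\label{lm-comm}
There are absolute constants $k$ and $\kappa_1>0$ with the following property. For every space $W$ of sufficiently large dimension, there are involutions $g_1,\dots,g_k\in\I(W^3)$ such that $\kappa(\Omega(W^3),T)\geq\kappa_1$, where $T=\{[g_i,g_j]\mid i\neq j\}$.
\end{lemma}

\begin{proof}
Put $L=\Omega(W^3)$, $Z=Z(L)$ and $n=3\dim W$. Let $y$ permute the three copies of $W$ cyclically. It is the commutator of two involutions of $\I(W^3)$, each interchanging two copies. So $y\in L$, and every conjugate of $y$ is a commutator of two involutions.

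In type (a), $|C_L(y)|\leq3^{n/3}(n/3)!$. In the other types, let $q$ be the order of the field. Then $W^3$ is a free module of rank $n/3$ over the group algebra of $\langle y\rangle$, and so $|C_L(y)|\leq q^{n^2/3}$, whereas $|L|\geq q^{n^2/2-n}$. Since $|Z|\leq n$, in all types the class of $yZ$ in $L/Z$ has at least $|L|^{1/4}$ elements when $n$ is large.

By Proposition~\ref{pr-cover}, every element of $L/Z$ is a product of an absolutely bounded number of conjugates of $yZ$. Apply this to the at most $k_0$ elements given by Proposition~\ref{pr-KLN}, and list all the involutions that occur, with repetitions, as $g_1,\dots,g_k$. Proposition~\ref{pr-kaz}(1) gives an absolute positive lower bound for $\kappa(L/Z,\overline T)$. Parts (4) and (3) of that proposition then give one for $\kappa(L,T)$.
\end{proof}

We next define the permutations that will move the blocks. Let $p$ be an odd prime and let $k$ be as in Lemma~\ref{lm-comm}. Choose $J\in\{3k+2,3k+3\}$ such that $3\nmid 2p-J$, and put $N=(3J+2)p$. Consider the $N$ points
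$$a_{j,i},\ b_{j,i}\quad(0\leq j\leq J),\qquad c_{j,i}\quad(1\leq j\leq J),$$
where $i$ runs over the integers modulo $p$. Let $x_0$ be the permutation that adds $1$ to the second index, and let
\begin{align*}
t_0={}&(a_{0,3},b_{0,1})(b_{0,2},a_{0,1})\\
&\cdot\prod_{j=1}^J(a_{j,3},b_{j,1})(b_{j,2},c_{j,1})(c_{j,2},a_{j,1})(b_{j-1,3},c_{j,3}).
\end{align*}
These $4J+2$ transpositions are disjoint. So $x_0$ and $t_0$ lie in $\A_N$ and have orders $p$ and $2$. The points $e_j=a_{j,2}$ with $1\leq j\leq J$ are called {\it special}. Note that $t_0$ fixes every special point, and also fixes the non-special point $a_{0,2}$.

\begin{lemma}\label{lm-perm}
The group $\langle x_0,t_0\rangle$ is transitive. The cycles of $z_0=t_0x_0$ are
$$(a_{0,2},a_{0,3},b_{0,2}),\qquad(e_j,a_{j,3},b_{j,2},c_{j,2})\quad(1\leq j\leq J),$$
and one further cycle, whose length $\ell$ is not divisible by $3$.
\end{lemma}

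\begin{proof}
The displayed cycles are read off from the definitions. Omit from $t_0$ the $J+1$ transpositions that involve a point $a_{j,1}$. The remaining $3J+1$ transpositions join the $3J+2$ cycles of $x_0$ into a tree. This proves transitivity, and it shows that their product with $x_0$ is an $N$-cycle. Restoring one transposition changes the number of cycles by one, so $z_0$ has at most $J+2$ cycles. Hence the points not displayed form a single cycle, of length $\ell=N-3-4J\equiv2p-J\pmod3$.
\end{proof}

\begin{lemma}\label{lm-large}
For each odd prime $p$ there are $n_0(p)$ and $\kappa_2(p)>0$ with the following property. If $V$ is a space with $\dim V\geq n_0(p)$, then $\Omega(V)$ contains an element $x$ of order $p$ and an involution $t$ such that $\kappa(\Omega(V),\{x,t\})\geq\kappa_2(p)$.
\end{lemma}

\begin{proof}
By (S3), write $V=W^N\perp R$ with $W$ split and $\dim R\leq2N$. We take $n_0(p)$ so large that $\dim W\geq4N$ and Lemma~\ref{lm-comm} applies to $W$. The copies of $W$ are called {\it blocks}. They are indexed by the $N$ points above, and $W_u$ denotes the block of the point $u$. Then $\Sy_N$ embeds in $\I(V)$, permuting the blocks and acting trivially on $R$. Since $\A_N$ is perfect, $\A_N\leq\Omega(V)$.

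For an ordered triple $Q$ of distinct points and $g\in\I(W^3)$, let $g[Q]$ act as $g$ on the sum of the three blocks of $Q$, and trivially on the other blocks and on $R$. Thus $g[Q]^\pi=g[Q\pi]$ for $\pi\in\Sy_N$. Let $g_1,\dots,g_k$ be as in Lemma~\ref{lm-comm}, and put $Q_i=(e_{3i-2},e_{3i-1},e_{3i})$.

Write $e=e_{3k+1}$ and $e'=e_{3k+2}$. Using (S4) in type (c), decompose $W_e=R'\perp R''$ with $R'\cong R$. Let $\sigma$ interchange $R$ and $R'$ by an isomorphism and its inverse, and act trivially on $R''$ and on the other blocks. By (S2), there is $g_0\in\I(W_{e'})$ with $g_0^2=1$ such that
$$\tau=g_0\,\sigma\,g_1[Q_1]\cdots g_k[Q_k]\in\Omega(V).$$
The factors act on different summands, so $\tau$ is an involution. It commutes with every permutation that fixes all special points, and in particular with $t_0$. Define
$$x=x_0,\qquad t=\tau t_0.$$
These elements of $\Omega(V)$ have orders $p$ and $2$. Call an element {\it short} if it is a word in $x$ and $t$ whose length is bounded in terms of $p$ alone.

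\medskip
\noindent{\bf Claim 1:} The $3$-cycle $\pi_0=(a_{0,2},a_{0,3},b_{0,2})$ is short.
\medskip

Put $z=tx=\tau z_0$. We decompose $V$ into $z$-invariant summands using Lemma~\ref{lm-perm}. On the blocks of the $3$-cycle and of the $\ell$-cycle, $z$ agrees with $z_0$.

For $1\leq i\leq k$, let $U$ be the sum of the blocks of $Q_i$. Then $z$ permutes $U$, $Uz_0$, $Uz_0^2$, $Uz_0^3$ cyclically, and it agrees with $z_0$ on the last three. So $z^4$ acts as $g_i$ on $U$, and $z^8$ is trivial on all four summands. In the same way, $z^8$ is trivial on the blocks of the $4$-cycles through the points $e_j$ with $j\geq3k+2$.

There remain $R$ and the blocks of the $4$-cycle through $e$. Here $z$ maps
$$R\to R'z_0\to R'z_0^2\to R'z_0^3\to R'\to R,$$
and $z^5$ is trivial on these summands, while $z^4$ is trivial on the four translates of $R''$.

Since $3\nmid40\ell$, we conclude that $z^{40\ell}=\pi_0^{\pm1}$.

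\medskip
\noindent{\bf Claim 2:} Every element of $\A_N$ is short.
\medskip

Let $\cC$ be the smallest set of $3$-cycles that contains $\pi_0$ and is closed under the following operations:
\begin{itemize}
\item[(i)] taking any $3$-cycle in the group generated by members of the set;
\item[(ii)] conjugating a member by $x_0$;
\item[(iii)] conjugating by $t_0$ a member that moves no special point.
\end{itemize}
In (iii), conjugation by $t_0$ has the same effect as conjugation by $t$. The finite sequence of operations producing $\cC$ depends only on $p$, so every element of $\langle\cC\rangle$ is short.

Let $O$ be the orbit of $a_{0,2}$ under $\langle\cC\rangle$. A transitive group generated by $3$-cycles is alternating, so $\cC$ contains all $3$-cycles on $O$. As $x_0$ normalizes $\langle\cC\rangle$ and maps $a_{0,2}$ to $a_{0,3}\in O$, we have $Ox_0=O$.

Let $u\in O$ be non-special with $u\neq a_{0,2}$. The three points moved by $\pi_0$ are non-special, so some member of $\cC$ moves $u$, $a_{0,2}$ and no special point. Its conjugate by $t_0$ lies in $\cC$ and moves both $ut_0$ and $a_{0,2}$. Hence $ut_0\in O$. The other points of $O$ are fixed by $t_0$, so $Ot_0=O$. By Lemma~\ref{lm-perm}, $O$ contains all $N$ points, and therefore $\langle\cC\rangle=\A_N$.

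\medskip
\noindent{\bf Claim 3:} For every triple $Q$ and all $i\neq j$ in $\{1,\dots,k\}$, the element $[g_i,g_j][Q]$ is short.
\medskip

By Claim 2, $\tau=tt_0$ is short, and we may assume that $Q$ consists of non-special points. Choose $\pi_i\in\A_N$ mapping $Q_i$ to $Q$ and fixing the special points outside $Q_i$. Then $\pi_i$ commutes with all factors of $\tau$ other than $g_i[Q_i]$. Hence
$$h_i=\tau\tau^{\pi_i}=g_i[Q_i]\,g_i[Q]$$
is short. The triples $Q_i$, $Q_j$ and $Q$ are pairwise disjoint, so $[h_i,h_j]=[g_i,g_j][Q]$. This proves Claim 3.

\medskip
Let $B$ be the sum of the blocks of two non-special points. By Claim 3 and Lemma~\ref{lm-comm}, for each other block $W_u$ the group $\Omega(B\perp W_u)$ has a set of short elements with Kazhdan constant at least $\kappa_1$. Since $\tau$ is short, so does $\Omega(B\perp W_e)^\tau$, and this group contains $\Omega(B\perp R')^\tau=\Omega(B\perp R)$. By Lemma~\ref{lm-product}, $\Omega(V)$ is a product of fewer than $2^N$ of these subgroups. As $N$ depends only on $p$, parts (2) and (1) of Proposition~\ref{pr-kaz} give the required bound.
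\end{proof}

\noindent{\bf Proof of Theorem~\ref{th1}:} Let $G$ be a $(2,p)$-generated nonabelian simple group. We first find $x$ and $t$ of orders $p$ and $2$ such that $\kappa(G,\{x,t\})\geq c$, where $c>0$ depends only on $p$. Every generating pair has a positive Kazhdan constant, so we may disregard finitely many groups. Two cases remain.

\medskip
\noindent{\bf Case 1}: $G$ is the central quotient of $\Omega(V)$, where $\dim V\geq n_0(p)$.

Take the images of the elements given by Lemma~\ref{lm-large}. They have Kazhdan constant at least $\kappa_2(p)$. In particular they generate $G$, so neither is trivial, and they have orders $p$ and $2$.

\medskip
\noindent{\bf Case 2}: $G$ is a large group of Lie type, with rank at most some $r=r(p)$.

Consider the pairs $(x,t)$ of elements of orders $p$ and $2$. By Proposition~\ref{pr-gen}, at least one third of them generate $G$. Partition the pairs according to the conjugacy classes of $x$ and $t$, and apply Lemma~\ref{lm-generic} to each part that contains a generating pair. It follows that a proportion at most $|G|^{-\gamma}<\frac13$ of all pairs generate $G$ without giving an $\eps$-expander. So $\Cay(G,\{x,x^{-1},t\})$ is an $\eps$-expander for some pair, and $\kappa(G,\{x,t\})$ is bounded below in terms of $p$.

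\medskip
This proves (1). For (2), put $S=\{t,t^x,\dots,t^{x^{p-1}}\}$. Since $x$ has prime order and does not commute with $t$, we have $|S|=p$. Conjugation by $x$ is an automorphism of $\Cay(G,S)$ that fixes the vertex $1$ and permutes its neighbours cyclically. Thus $\Cay(G,S)$ is arc-transitive.

Let $v$ be a unit vector in a nontrivial irreducible unitary representation of $G$, and put $\delta=\max_{s\in S}\|vs-v\|$. Then $\|vx^it-vx^i\|\leq\delta$ for all $i$. For some $p$-th root of unity $\zeta$, the projection
$$v'=\frac1p\sum_{i=0}^{p-1}\zeta^{-i}vx^i$$
of $v$ to the $\zeta$-eigenspace of $x$ has norm at least $1/\sqrt p$. It satisfies $v'x=\zeta v'$ and $\|v't-v'\|\leq\delta$. Apply Proposition~\ref{pr-kaz}(4) to $v'/\|v'\|$, with $Z=1$ and $T=\{x,t\}$. The element $s$ that it provides must be $t$, and hence $\delta\geq c/(2\sqrt p)$. By Proposition~\ref{pr-kaz}(3), $\kappa(G,S)\geq c/(2p)$, and (2) follows.

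The last sentence of the theorem follows from Proposition~\ref{pr-gen}. \qed

\medskip
\noindent{\bf Proof of Corollary~\ref{cor}:} The nonabelian simple groups of order prime to $3$ are the Suzuki groups. These groups and the groups $\PSp(4,q)$ have order divisible by $5$. So Theorem~\ref{th1}, with $p=3$ or $p=5$, covers all but finitely many nonabelian simple groups. By \cite{MSW}, each remaining group is generated by an involution $t$ and another element $x$, and $x^2\neq1$ because the group is not dihedral. This gives finitely many further connected cubic graphs, and we decrease $\eps$ to include them. \qed

\end{document}
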